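# Triangulation of Minimum Treewidth in Time $2^{O(k\lg k)}n^4$

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that triangulates an $n$-vertex graph of treewidth $k$ optimally in time $2^{O(k\lg k)}n^4$. The best previous dependence on $k$ is due to Korhonen and Lokshtanov, who take time $2^{O(k^2)}n^4$ for the optimum and $2^{O(k\lg k/\varepsilon)}n^4$ for a factor-$(1+\varepsilon)$ approximation. Our algorithm starts from their reduction to a problem with $O(k)$ terminals. We show that either $2^{O(k\lg k)}$ separators suffice to solve that problem, or the graph contains a long chain of connected pieces, one of which can be replaced by a smaller piece without changing the answer.

## 1 INTRODUCTION

The input to TREEWIDTH is an $n$-vertex graph $G$ and an integer $k$. The task is to find a tree decomposition of width at most $k$, or to report that none exists. Making each bag a clique turns such a decomposition into a *triangulation* of $G$ with clique number at most $k+1$. Junction-tree inference and many other dynamic programs take time exponential in this number, so a constant factor lost in the width is expensive later.

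In this paper we solve TREEWIDTH exactly in time $2^{O(k\lg k)}n^4$ (Theorem 5.2). This improves the $2^{O(k^2)}n^4$ bound of [Korhonen and Lokshtanov, 2023], which to our knowledge had the best dependence on $k$ so far. It also removes the error from their approximation scheme, whose time is $2^{O(k\lg k/\varepsilon)}n^4$. As a consequence, optimal triangulations can be found in polynomial time for $k=O(\lg n/\lg\lg n)$, where the previous range was $k=O(\sqrt{\lg n})$.

Much earlier work trades accuracy for speed. Building on [Robertson and Seymour, 1995], [Amir, 2001] obtained factors $3\frac23$, $4$ and $4\frac12$ in time $2^{O(k)}n^{O(1)}$, and factor $O(\lg k)$ in polynomial time. Time $2^{O(k)}n$ was later shown to suffice for factor 5 [Bodlaender et al., 2016a] and for factor 2 [Korhonen, 2021]. The best factor in polynomial time is $O(\sqrt{\lg k})$ [Feige et al., 2008], and a recent preprint shows that every constant factor is NP-hard [Bonnet, 2026]. Older exact algorithms take time $O(n^{k+2})$ [Arnborg et al., 1987] and $2^{O(k^3)}n$ [Bodlaender, 1996]. Compared with the single-exponential algorithms, we bring the factor down to 1 at the price of a factor $O(\lg k)$ in the exponent.

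Apart from textbook facts, the only result we assume is the reduction of [Korhonen and Lokshtanov, 2023], stated as Theorem 2.3. We also borrow several ideas.

- Chains of minimum separators were used by [Marx et al., 2013]. Grouping the pieces between them by connectivity, and recursing when the flow grows or splits, follows the "blocks and bundles" of [Kim et al., 2020] for edge cuts.
- The dynamic program of Section 3.3 is in the style of [Arnborg et al., 1987, Bouchitté and Todinca, 2001].
- Moving a separator along disjoint paths appears in [Bellenbaum and Diestel, 2002] and in the pulling lemma of Korhonen and Lokshtanov.
- Doing expensive work where the rest of the bag is smallest underlies the typical sequences of [Bodlaender and Kloks, 1996]. Exchanging a subgraph for an equivalent one is familiar from protrusion replacement [Bodlaender et al., 2016b].

Section 2 gives definitions and states the reduction. Section 3 presents a procedure that either lists all the separators we need or finds a structure that we call a ladder. Section 4 shows how to shrink a ladder. Section 5 combines the two.

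## 2 TREEWIDTH

For a graph $G(V,E)$ we write $n=|V|$ and $m=|V|+|E|$. The set of vertices outside $U$ with a neighbor in $U$ is $N(U)$. Disjoint paths are vertex-disjoint, and a path may be a single vertex.

**Definition 2.1 ([Robertson and Seymour, 1986])** *A tree decomposition of $G$ is a tree $T$ with a nonempty subtree $T_v$ for each $v\in V$, such that adjacent vertices have intersecting subtrees. The bag of a node $t$ is $\beta(t)=\{v\mid t\in T_v\}$. The width is the largest bag size minus one, and the treewidth of $G$ is the least possible width.*

The *adhesion* of a tree edge $e$ is $S_e=\{v\mid e\text{ is an edge of }T_v\}$. The two components of $T-e$ are the *sides* of $e$. A vertex $v$ *meets* a side if $T_v$ intersects it. A set *lies on* a side if the subtrees of all its members are contained in that side. A connected set disjoint from $S_e$ lies on one side of $e$.

A *separation* is a pair $\sigma=(A,B)$ with $A\cup B=V$ and no edge between $A\setminus B$ and $B\setminus A$. Its *separator* is $S(\sigma)=A\cap B$, and its *order* is $|S(\sigma)|$. We write $(A,B)\le(A',B')$ if $A\subseteq A'$ and $B\supseteq B'$. A tree edge $e$ induces a separation with separator $S_e$, formed by the sets of vertices that meet its two sides.

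**Definition 2.2** *Let $W\subseteq V$ be a set of terminals. The vertices counted at a node $t$ are*
$$\gamma(t)=(W\cap\beta(t))\cup\bigcup_{e\ni t}S_e .$$
*The load of a tree decomposition is $\max_t|\gamma(t)|$. The least possible load is $\mathrm{ld}(G,W)$.*

Thus a non-terminal that occurs in only one bag costs nothing. Contracting a tree edge $tt'$ with $\gamma(t)\subseteq\gamma(t')$ does not raise the load. When no such edge is left, root the tree anywhere. Every non-root node is then the top node of some $T_v$. We therefore keep the trees that we compute at no more than $n+1$ nodes.

The *torso* of $X\subseteq V$ is obtained from $G[X]$ by making $N(C)$ a clique for every component $C$ of $G-X$. In SUBSET TREEWIDTH we are given $G$, $k$ and $W\subseteq V$ with $|W|=k+2$. We must either return a set $X\supseteq W$ with a tree decomposition of its torso of width at most $k$, or correctly report that the treewidth of $G$ exceeds $k$.

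**Theorem 2.3 ([Korhonen and Lokshtanov, 2023], Section 2.1)** *If SUBSET TREEWIDTH is solvable in time $f(k)m^c$, with $f$ increasing, then TREEWIDTH is solvable in time*
$$f(O(k))\cdot O((nk)^{c+1})+k^{O(1)}n^4+2^{O(k)}n^2 .$$

We will normalize decompositions with the following operation.

**Lemma 2.4 (Retraction)** *Let $T'$ be a side of $e$, and let $t$ be the end of $e$ in $T'$. Suppose that $U\subseteq V\setminus W$ and that every vertex of $N(U)$ meets $T'$. For each $v\in U$, replace $T_v$ by $T_v\cap T'$, or by $\{t\}$ if this intersection is empty. The result is a tree decomposition in which $U$ lies on $T'$, and no adhesion and no set $\gamma(\cdot)$ has grown.*

PROOF Take an edge $uv$ with $u\in U$, and a node common to the old $T_u$ and $T_v$. If this node is in $T'$, it is still common. Otherwise both new subtrees contain $t$, because a subtree that intersects both sides contains $t$. No subtree gains an edge, and no terminal is moved. ∎

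From now on $\kappa=k+1$, every terminal set has at most $2\kappa$ vertices, and
$$d=2\kappa+1,\qquad M=(2d\kappa+1)(6d+2),\qquad L=\kappa^3(M+1)=O(\kappa^6).$$

## 3 USING CHAINS OF MINIMUM SEPARATORS

### 3.1 TIGHT SEPARATIONS AND LADDERS

A separation $(A,B)$ is *tight* if, for every non-terminal $v\in A\cap B$, some path from $W\setminus B$ to $W\setminus A$ meets $A\cap B$ only in $v$. There can be $n^{\Omega(1)\cdot\kappa}$ such separators of size at most $\kappa$, for example when two terminals are joined by $\kappa$ very long paths. We show that an abundance of them always has a cause of this kind.

**Definition 3.1** *A ladder of length $l$ and width $\lambda$, $1\le\lambda\le\kappa$, consists of pairwise disjoint $\lambda$-element sets $X_0,\dots,X_l$ (cross-sections), sets $Q_1,\dots,Q_l$ (cells), and a set $Y$ of at most $\kappa$ vertices, such that:*

- *(L1) The cells avoid $W\cup Y$. We have $Q_j\supseteq X_{j-1}\cup X_j$ and $Q_j\cap Q_{j+1}=X_j$, and nonconsecutive cells are disjoint.*
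- *(L2) If $v$ is in a cell and $v\notin X_0\cup X_l$, then each neighbor of $v$ is in $Y$ or shares a cell with $v$.*
- *(L3) Each $G[Q_j]$ is connected and contains $\lambda$ disjoint paths from $X_{j-1}$ to $X_j$.*

We write $Q[i,j]=Q_i\cup\dots\cup Q_j$. The paths of (L3) concatenate into $\lambda$ disjoint *rails*, each of which meets every cross-section once.

### 3.2 LISTING THE SEPARATORS

A *labeling* is a triple $(Z_1,Z_2,Y)$ of disjoint vertex sets whose union contains $W$. Its *regions* are the components of $G-(Z_1\cup Z_2\cup Y)$. The *flow* $\lambda(C)$ of a region $C$ is the largest number of disjoint paths in $G[C]$ from neighbors of $Z_1$ to neighbors of $Z_2$. The labeling is *feasible* if no edge joins $Z_1$ to $Z_2$ and
$$|Y|+\sum_C\lambda(C)\le\kappa .$$

Take a region $C$ of a feasible labeling with $\lambda=\lambda(C)\ge1$, and let $H=G[C\cup Z_1\cup Z_2]$. A *chain* for $C$ is a sequence of separations $(A_j,B_j)$ of $H$, $0\le j\le N+1$, such that:

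- the first is $(Z_1,V(H))$ and the last is $(V(H),Z_2)$;
- all the others have order $\lambda$;
- $A_j\cap B_{j+1}=\emptyset$ for $0\le j\le N$.

A chain is increasing, and its separators $X_j=A_j\cap B_j$ are pairwise disjoint. Fix $\lambda$ paths realizing $\lambda(C)$ and extend them to $Z_1$ and $Z_2$. Each of these *flow paths* meets each $X_j$ exactly once, in order.

A chain is *maximal* if no separation can be inserted into it. By Menger's theorem a maximal chain has $N\ge1$. An attempted insertion takes at most $\lambda+1$ augmenting-path searches, so a maximal chain can be found in time $O(\kappa nm)$.

Procedure *list-sep* is shown in Figure 1. We run it from each of the $3^{|W|}$ labelings with $Z_1\cup Z_2\cup Y=W$.

---

PROCEDURE list-sep($Z_1,Z_2,Y$)

1. If the labeling is infeasible, return. If all regions have flow 0, add $Y$ to the list $\mathcal S$ and return.
2. Choose a region $C$ of positive flow and compute a maximal chain for it.
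3. Set $i_0=1$. As long as one exists, let $i_{q+1}$ be the least $j$ with $i_q<j\le N$ such that $G[B_{i_q}\cap A_j]$ is connected. If $i_L$ is defined, stop the whole search and output the ladder with cross-sections $X_{i_0},\dots,X_{i_L}$, cells $B_{i_{q-1}}\cap A_{i_q}$, and the set $Y$.
4. Mark the indices $0$, $N$, $N+1$, and all $i_q$ and $i_q-1$.
5. For each marked $j$ with $1\le j\le N$, recurse on every distribution of $X_j$ among $Z_1,Z_2,Y$, except the two that put all of $X_j$ in $Z_1$ or all of it in $Z_2$.
6. For each two successive marked indices $i<j$, recurse on $(Z_1\cup X_i,\,Z_2\cup X_j,\,Y)$.

---

Figure 1: List separators or find a ladder.

**Lemma 3.2** *The search either outputs a ladder of length $L$, or produces a list $\mathcal S$ that contains the separator of every tight separation of order at most $\kappa$.*

PROOF Every recursive call labels a new vertex, so the search terminates.

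Suppose that it stops in step 3. The cells are subsets of $C$, and (L1) follows from the definition of a chain. The sets $A_{i_0},Q_1,\dots,Q_L,B_{i_L}$ form a path decomposition of $H$, and all neighbors of $C$ outside $H$ are in $Y$. This gives (L2). The choice of the $i_q$ and the flow paths give (L3).

Otherwise let $(A,B)$ be tight of order at most $\kappa$. Say that a labeling *agrees* with it if $Z_1\subseteq A\setminus B$, $Z_2\subseteq B\setminus A$ and $Y\subseteq A\cap B$. One initial labeling agrees. An agreeing labeling is feasible, since each of its $\sum_C\lambda(C)$ disjoint paths contains a vertex of $(A\cap B)\setminus Y$.

An agreeing call that passes step 1 makes an agreeing recursive call. If some marked $X_j$ is contained in neither $A\setminus B$ nor $B\setminus A$, step 5 makes it. Otherwise, since $X_0\subseteq A\setminus B$ and $X_{N+1}\subseteq B\setminus A$, some successive marked $i<j$ have $X_i\subseteq A\setminus B$ and $X_j\subseteq B\setminus A$. Then step 6 makes it.

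So we reach an agreeing labeling in which all flows are 0. Here $Y$ separates $Z_1$ from $Z_2$. A vertex of $(A\cap B)\setminus Y$ would be a non-terminal, and tightness would give a path from $Z_1$ to $Z_2$ avoiding $Y$. Hence $Y=A\cap B$. ∎

**Lemma 3.3** *The search takes time $2^{O(\kappa\lg\kappa)}m^2$, and $|\mathcal S|\le2^{O(\kappa\lg\kappa)}$.*

PROOF Put
$$\theta=\frac1{4L(\kappa+1)^2},\qquad \delta=\frac\theta\kappa,\qquad \eta=\delta\theta^2,\qquad \omega(a)=\theta\,a!\,\delta^a\quad(1\le a\le\kappa).$$
Whenever all arguments are between 1 and $\kappa$,
$$\eta^a\le\omega(a)\le1,\qquad \omega(a+1)\le\theta\,\omega(a),\qquad \binom{a+b}{a}\omega(a)\omega(b)=\theta\,\omega(a+b).\tag{1}$$
Give a feasible labeling the *weight* $\eta^{|Y|}\prod_C\omega(\lambda(C))$, where the product is over regions of positive flow. The weight is between $\eta^\kappa$ and 1.

By (1), a collection of regions of total flow at least $a\ge1$ contributes a factor of at most $\omega(a)$. The factor is at most $\theta\omega(a)$ if the total flow exceeds $a$, or if two of the regions have positive flow.

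We claim that the feasible children of a call together have at most half its weight. Regions other than $C$ do not change. So it is enough to bound the factors that replace $\omega(\lambda)$, where $\lambda=\lambda(C)$.

*Step 5.* Fix $j$ and the numbers $a,b,s$ of vertices of $X_j$ sent to $Z_1,Z_2,Y$. There are $\lambda!/(a!\,b!\,s!)$ such children. In a feasible one, the flow paths show that the new regions inside $B_j\setminus A_j$ have total flow at least $a$, and those inside $A_j\setminus B_j$ have total flow at least $b$. The relevant subpaths have nonempty interiors, because no edge joins the new $Z_1$ and $Z_2$.

If $s=0$, then $a,b\ge1$, and the factors sum to at most $\binom\lambda a\omega(a)\omega(b)=\theta\omega(\lambda)$. If $s\ge1$, they sum to at most
$$\frac{\lambda!}{a!\,b!\,s!}\;\eta^s\,(a!\,\delta^a)(b!\,\delta^b)\le\lambda!\,\delta^\lambda\theta^{2s}\le\theta\omega(\lambda).$$
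This bound also holds when $a$ or $b$ is 0.

*Step 6.* Take a feasible child for $i<j$, and let $O=V(H)\setminus(A_i\cup B_j)$. The components of $G[O]$ are new regions, and the flow paths give them total flow at least $\lambda$.

If $j=i+1$, the total exceeds $\lambda$. Otherwise Menger's theorem would give $\lambda$ vertices of $O$ separating $A_i$ from $B_j$ in $H$, and the chain would not be maximal.

If $j>i+1$, then $i$ is one of the $i_q$, and $G[B_i\cap A_j]$ is disconnected by steps 3 and 4. Since $C$ is connected, each component of this graph meets $X_i\cup X_j$. It therefore contains the segment of a flow path from $X_i$ to $X_j$. So at least two new regions have positive flow.

In both cases the factor is at most $\theta\omega(\lambda)$.

Step 5 considers at most $2L$ indices, each with at most $(\kappa+1)^2-2$ triples $(a,b,s)$. Step 6 makes at most $2L+1$ calls. All the factors thus sum to at most $2L(\kappa+1)^2\theta\omega(\lambda)=\omega(\lambda)/2$, which proves the claim.

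The feasible calls in one search tree therefore have total weight at most 2. Over all the trees, there are at most $2\cdot3^{|W|}\eta^{-\kappa}=2^{O(\kappa\lg\kappa)}$ feasible calls. Each computes one chain and makes $O(L3^\kappa)$ calls, and feasibility is tested in time $O(\kappa m)$. ∎

### 3.3 DECOMPOSING WITH THE LIST

**Lemma 3.4** *If the search finds no ladder, then in time $2^{O(\kappa\lg\kappa)}m^2$ we can find a decomposition of minimum load or determine that $\mathrm{ld}(G,W)>\kappa$.*

PROOF We try each $\ell\le\kappa$. Let $\mathcal B$ consist of the sets of size at most $\ell$ that are unions of a subset of $W$ and at most three members of $\mathcal S$. A *piece* is a component of $G-\Omega$ that contains a terminal, for some $\Omega\in\mathcal B$. Note that $\emptyset\in\mathcal B$.

Recursively, call a piece $C$ *good* if there is an $\Omega\in\mathcal B$ such that $N(C)\subseteq\Omega$, $\Omega\cap C\ne\emptyset$, and all pieces of $G-\Omega$ inside $C$ are good. There are at most $|W||\mathcal B|$ pieces, so the good ones can be found within the time bound. We show that $\mathrm{ld}(G,W)\le\ell$ exactly when all components of $G$ that contain a terminal are good.

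Let $C$ be good, with witness $\Omega$. We decompose $G[C\cup N(C)]$ as follows. The root bag consists of $N(C)$, $\Omega\cap C$, and the terminal-free components of $G-\Omega$ inside $C$. Below the root we attach the decompositions of the pieces of $G-\Omega$ inside $C$. Only vertices of $\Omega$ are counted at the root, even after it is attached to a parent along $N(C)$. Finally we join the decompositions of the components of $G$ at a bag that holds all terminal-free components. The load is at most $\ell$.

For the reverse direction, take a decomposition of load at most $\ell$. We may assume that $T$ has maximum degree at most 3. Indeed, a node $t$ can be split into a path of nodes with bag $\gamma(t)$, with the rest of $\beta(t)$ added to one of them. Among such decompositions choose one that minimizes $\sum_e|S_e|$.

Let $v\in S_e\setminus W$, and fix a side of $e$. Let $U$ consist of $v$ and the components of $G-S_e$ that lie on this side and are adjacent to $v$. Every vertex of $N(U)$ meets the other side. If $U$ had no terminal, Lemma 2.4 would remove $v$ from $S_e$, contradicting minimality. So on each side $v$ is adjacent to a component containing a terminal. Hence every tree edge induces a tight separation, and $\gamma(t)\in\mathcal B$ for all $t$.

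It remains to show that a piece $C$ is good whenever $N(C)\subseteq\gamma(t)$ for some $t$. We use induction on $|C|$. Let $t'$ be a node nearest to $t$ with $\gamma(t')\cap C\neq\emptyset$; one exists because $C$ contains a terminal. If $t'\ne t$, let $e$ be the last edge on the path from $t$ to $t'$. Then $S_e$ misses $C$, so $C$ lies on the side of $t'$, and every vertex of $N(C)$ meets both sides. In either case $N(C)\subseteq\gamma(t')$. By induction, $\Omega=\gamma(t')$ witnesses that $C$ is good. ∎

## 4 USING LADDERS

In this section we show that a well-chosen cell of a long ladder affects the load only through one number.

### 4.1 CHOOSING A CELL

**Definition 4.1** *A ladder is centered if its cells are numbered by an interval of integers containing $[-3d,3d]$, and a set $Y'\subseteq Y$ is given, such that:*

- *(C1) Every two vertices of $Y$ are joined by $\kappa+1$ internally disjoint paths that avoid $Q_0$.*
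- *(C2) $Y'$ contains every vertex of $Y$ that has a neighbor in $Q[-3d,3d]$.*
- *(C3) Every vertex of $Y'$ has neighbors in at least $d$ cells of index below $-3d$, and in at least $d$ cells of index above $3d$.*

We write $X^-=Q_{-1}\cap Q_0$ and $X^+=Q_0\cap Q_1$. The *interior* of $Q_0$ is $Q_0\setminus(X^-\cup X^+)$.

**Lemma 4.2** *From a ladder of length $L$ we can obtain, in time $\kappa^{O(1)}m$, a centered ladder in which $Q_0$ has nonempty interior.*

PROOF Form $\kappa^3$ groups of $M$ consecutive cells, skipping one cell after each group. The groups are connected and pairwise disjoint. A pair of vertices of $Y$ *occurs* in a group if both have neighbors there, and it is *rare* if it occurs in at most $\kappa+1$ groups. Since $(\kappa+1)\binom\kappa2<\kappa^3$, there is a group in which no rare pair occurs. Restrict the ladder to this group, and restrict $Y$ to the vertices with a neighbor in it. The other groups supply the paths for (C1).

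For each $y\in Y$, mark the first $d$ and the last $d$ cells in which $y$ has a neighbor, or all of them if there are fewer. At most $2d\kappa$ cells are marked, so there is a run of $6d+2$ unmarked cells. Merge its two middle cells into one cell $Q_0$. The interior of $Q_0$ contains a former cross-section. Let $Y'$ be the set of vertices of $Y$ with a neighbor in the run. Then (C2) holds, and the marked cells give (C3). ∎

### 4.2 THE COST OF A CELL

For separations $\sigma,\tau$ let $c(\sigma,\tau)=|S(\sigma)\cup S(\tau)|$. Consider a graph on a vertex set $Q\supseteq X^-\cup X^+$. A *sweep* of it is a sequence of separations
$$(X^-,Q)=\tau_0\le\tau_1\le\dots\le\tau_s=(Q,X^+).$$
The *cost* of the sweep is $\max_i c(\tau_{i-1},\tau_i)$, and $h(Q)$ is the least possible cost. Let $\widehat Q$ be the graph obtained by making each of $X^-$ and $X^+$ a clique.

**Lemma 4.3** *We have $h(Q)=\mathrm{ld}(\widehat Q,X^-\cup X^+)$, and a decomposition of load $\ell$ yields a sweep of cost at most $\ell$. If $Q$ is a cell of a ladder of width $\lambda$, then $\lambda+1\le h(Q)\le2\lambda$.*

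PROOF Given a sweep $\tau_i=(A_i,B_i)$, the bags $B_{i-1}\cap A_i$ form a path decomposition of $\widehat Q$. Since $X^-\subseteq A_{i-1}$ and $X^+\subseteq B_i$, every counted vertex of the $i$th bag is in $S(\tau_{i-1})\cup S(\tau_i)$.

Conversely, a decomposition of $\widehat Q$ has a bag containing $X^-$ and a bag containing $X^+$. Take the separations induced along the tree path between them, and add $(X^-,Q)$ and $(Q,X^+)$ at the two ends. Consecutive separators in this sweep are counted at a common node.

Now let $Q$ be a cell. The sweep with $s=1$ costs $2\lambda$. By (L3), every separator in a sweep has at least $\lambda$ vertices. Some two consecutive separators differ, so the cost is at least $\lambda+1$. ∎

Write $X^-=\{x_1,\dots,x_\lambda\}$ and $X^+=\{x'_1,\dots,x'_\lambda\}$. For $1\le g\le\lambda$, the *gadget* $J_g$ has vertex set $X^-\cup X^+$. It consists of a clique on $X^-$, a clique on $X^+$, all edges $x_ix'_i$, and all edges $x_ix'_j$ with $i,j\le g$.

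**Lemma 4.4** *The gadget $J_g$ satisfies (L3), and $h(J_g)=\lambda+g$.*

PROOF Property (L3) is immediate. A sweep of cost $\lambda+g$ first exchanges $x_1,\dots,x_g$ for $x'_1,\dots,x'_g$ in the separator, and then exchanges the other pairs one at a time. Contracting $x_ix_i'$ for all $i>g$ gives a clique on $\lambda+g$ vertices, so every decomposition has a bag of at least that size. All vertices are terminals, so Lemma 4.3 gives the lower bound. ∎

### 4.3 REPLACING A CELL

To *replace $Q_0$ by $Q^*$* in a centered ladder, first delete the interior of $Q_0$ and all edges inside $Q_0$. Then add a set $R$ of new non-terminals, any edges inside $Q^*=X^-\cup R\cup X^+$, and any edges between $R$ and $Y'$.

**Lemma 4.5** *Let $G$ have a centered ladder and a given decomposition of load $\ell\le\kappa$. Let $G^*$ arise by replacing $Q_0$ by $Q^*$. Suppose that $h(Q_0)>\kappa$, or that a sweep of $Q^*$ of cost at most $h(Q_0)$ is given. Then we can construct a decomposition of $G^*$ of load at most $\ell$ in time $\kappa^{O(1)}m^2$, where $m$ bounds the size of both graphs.*

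PROOF We first normalize the decomposition so that the following holds for every tree edge $e$.

> (N) If $Q_i$ and $Q_j$, $i<j$, lie on the same side of $e$, and every vertex of $Y$ with a neighbor in $Q[i,j]$ meets that side, then $Q[i,j]$ lies on that side.

Suppose that (N) fails. Since $Q[i,j]$ is connected, $S_e$ intersects $U=Q[i,j]\setminus(Q_i\cup Q_j)$. By (L2), Lemma 2.4 applies to $U$, and it decreases $\sum_e|S_e|$. So (N) holds after at most $\kappa n$ retractions.

Adhesions have at most $\kappa$ vertices, so by (C1) the subtrees $T_y$, $y\in Y$, intersect pairwise. By the Helly property of subtrees they share a node. Make this node the root; if $Y=\emptyset$, any root will do. Note also that an adhesion intersects at most $2\kappa=d-1$ cells. We derive two facts.

> (F1) For every $e$, either $Y'\subseteq S_e$, or $Q[-3d,3d]$ lies on the root side of $e$.

Indeed, a vertex $y\in Y'\setminus S_e$ lies on the root side. By (C3), it has neighbors in two cells that miss $S_e$, one of index below $-3d$ and one of index above $3d$. Both cells lie on the root side. All of $Y$ meets that side, so (N) applies.

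> (F2) If $S_e$ intersects $Q_j$ and $|j|\le d$, then $Q[-2d,j-d]$ and $Q[j+d,2d]$ lie on opposite sides of $e$.

Here (F1) gives $Y'\subseteq S_e$. By (C2), the condition on $Y$ in (N) then holds for both sides and all indices in $[-3d,3d]$. Call a cell in this range *clean* if it misses $S_e$. Each of the intervals
$$[-3d,-2d-1],\quad[j-d,j-1],\quad[j+1,j+d],\quad[2d+1,3d]$$
contains the index of a clean cell. By (N), a clean cell before $Q_j$ and a clean cell after $Q_j$ cannot lie on the same side. So all clean cells before $Q_j$ lie on one side, and all those after it lie on the other. Applying (N) on each side proves (F2).

**Case 1: one of $Q_{-d}$, $Q_d$ intersects no adhesion.** By symmetry, let it be $Q_d$. Since $Q_d$ is connected, there is a node $t$ with $T_v=\{t\}$ for all $v\in Q_d$. We have $Y'\subseteq\beta(t)$. This is clear if $t$ is the root, and otherwise it follows from (F1) for the edge from $t$ to its parent.

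Give each $x\in X^-$ the union of the subtrees of the vertices on its rail within $Q[0,d]$. This union is a subtree containing $t$. Give every vertex of $U^*=(Q^*\cup Q[1,d])\setminus X^-$ the subtree $\{t\}$.

All edges inside $U^*\cup X^-\cup Y'$ are now covered at $t$. Any other edge that has an end in $U^*$ is an old edge with that end in $Q_d$, whose subtrees did not change. The remaining edges are old, and the subtrees of their ends did not shrink. So we have a decomposition of $G^*$.

At any node, a newly counted vertex must belong to $X^-$. It takes the place of a vertex on its rail that was counted there and no longer is. The rails are disjoint, so the load does not grow.

**Case 2: some $S_{e_1}$ intersects $Q_{-d}$, and some $S_{e'}$ intersects $Q_d$.** By (F2), $e_1$ has $Q_{-2d}$ and $Q[0,2d]$ on opposite sides, while $e'$ has $Q[-2d,0]$ and $Q_{2d}$ on opposite sides. So both edges are on the tree path from the subtree occupied by $Q_{-2d}$ to the one occupied by $Q_{2d}$. The position of $Q_0$ shows that $e_1$ comes strictly first. Let $e_1,\dots,e_r=e'$ be the consecutive edges of this part of the path, with $e_i=t_{i-1}t_i$. By (F1), $Y'\subseteq S_{e_i}$ for all $i$.

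Let $H=G[Q[-2d,2d]]$. Consider a tree edge that leaves the path at $t_i$, where $0<i<r$. The cells $Q_{-2d}$ and $Q_{2d}$ both lie on its side containing $t_i$, and $Y'\subseteq\beta(t_i)$. By (N), all of $H$ lies on that side. So the branches hanging from $t_1,\dots,t_{r-1}$ contain no vertex of $H$.

Let $\sigma_1\le\dots\le\sigma_r$ be the separations of $H$ induced by $e_1,\dots,e_r$. Then
$$|\gamma(t_i)\setminus V(H)|+c(\sigma_i,\sigma_{i+1})\le\ell\qquad(0<i<r).\tag{2}$$
Choose $p$ to minimize $o=|S_{e_p}\setminus V(H)|$. By (2),
$$c(\sigma_i,\sigma_{i+1})\le\ell-o\qquad(0<i<r).\tag{3}$$
We will rearrange the path so that all of $Q^*$ is swept at $e_p$.

*Uncrossing.* Define
$$(A,B)\wedge(A',B')=(A\cap A',B\cup B'),\qquad (A,B)\vee(A',B')=(A\cup A',B\cap B').$$
Let $\xi^-=(Q[-2d,-1],Q[0,2d])$ and $\xi^+=(Q[-2d,0],Q[1,2d])$. These are separations of $H$ with separators $X^-$ and $X^+$, and
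$$\sigma_1\le\xi^-\le\xi^+\le\sigma_r .$$
Consider the separations $(A,B)$ of $H$ that have the first cross-section of $H$ in $A$ and the last one in $B$. They include the $\sigma_i$ and $\xi^\pm$, and they are closed under $\wedge$ and $\vee$. For any two of them, $\sigma$ and $\tau$, and for $\xi\in\{\xi^-,\xi^+\}$,
$$c(\sigma\wedge\xi,\tau\wedge\xi)\le c(\sigma,\tau),\qquad c(\sigma\vee\xi,\tau\vee\xi)\le c(\sigma,\tau).\tag{4}$$

To see this, write $\sigma=(A,B)$ and $\xi=(A_\xi,B_\xi)$. Let $\pi$ be the partial map that fixes $A_\xi$ and sends each rail vertex in $B_\xi$ to the vertex of $S(\xi)$ on its rail. We have
$$S(\sigma\wedge\xi)=(S(\sigma)\cap A_\xi)\cup(A\cap S(\xi)).$$
For $x\in A\cap S(\xi)$, the rail from $x$ to the last cross-section runs from $A$ to $B$. It therefore contains some $v\in S(\sigma)$, and $\pi(v)=x$. Thus $S(\sigma\wedge\xi)\subseteq\pi(S(\sigma))$. The same holds for $\tau$ with the same map $\pi$, which gives the first inequality. The second is symmetric.

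The separations $(\sigma_i\wedge\xi^+)\vee\xi^-$ increase from $\xi^-$ to $\xi^+$. Restricted to $Q_0$ they form a sweep, and by (3) and (4) its cost is at most $\ell-o$. Hence $h(Q_0)\le\ell-o\le\kappa$. By hypothesis, we then have a sweep of $Q^*$ of cost at most $\ell-o$.

*The new decomposition.* Let $H^*$ be $H$ with $Q_0$ replaced by $Q^*$. A separation of $H$ that is $\le\xi^-$ or $\ge\xi^+$ has all of $Q_0$ in one part. Substituting $Q^*$ there makes it a separation of $H^*$ with the same separator. Likewise, a term $(A,B)$ of the sweep of $Q^*$ extends to the separation $(A\cup Q[-2d,-1],\,B\cup Q[1,2d])$. We obtain an increasing sequence of separations of $H^*$:
$$\sigma_1\wedge\xi^-,\dots,\sigma_r\wedge\xi^-,\quad\text{the sweep of }Q^*,\quad\sigma_1\vee\xi^+,\dots,\sigma_r\vee\xi^+ .\tag{5}$$
Its three parts run from $\sigma_1$ to $\xi^-$, from $\xi^-$ to $\xi^+$, and from $\xi^+$ to $\sigma_r$. Any two consecutive terms have $c\le\ell-o$.

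Assign $\sigma_i\wedge\xi^-$ to $e_i$ for $i<p$, and $\sigma_i\vee\xi^+$ to $e_i$ for $i>p$. Subdivide $e_p$, and assign to the new edges, in order, the terms of (5) from $\sigma_p\wedge\xi^-$ to $\sigma_p\vee\xi^+$.

Each inner node of the resulting path is between two edges carrying terms $(A,B)\le(A',B')$. Its new bag is $B\cap A'$, together with $\beta(t_i)\setminus V(H)$ if the node is $t_i$, or with $S_{e_p}\setminus V(H)$ if the node is new. All other bags, including those of $t_0$ and $t_r$, are unchanged.

Since (5) increases from $\sigma_1$ to $\sigma_r$, the bags containing any one vertex form a nonempty subtree. The part of an adhesion on the path that lies in $H^*$ is the separator of the assigned term. It remains to check the edges of $G^*$.

- An edge of $H^*$ inside the first part of $\sigma_1$, or inside the second part of $\sigma_r$, is covered by an unchanged bag. For any other edge of $H^*$, take the first term $(A',B')$ of (5) with both ends in $A'$. Both ends are in the second part of the preceding term, so the edge is covered.
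- An edge leaving $V(H^*)$ at a vertex $v$ is still covered if the subtree of $v$ is unchanged. Otherwise $v$ occurs in a bag on the path from $t_0$ to $t_r$, and $v\notin Q_{-2d}\cup Q_{2d}$. The other end is then in $Y'$, which is contained in every bag on that path.
- Edges outside $H^*$ are covered as before.

A new node counts at most $o+(\ell-o)=\ell$ vertices. The nodes $t_1,\dots,t_{r-1}$ count at most $\ell$ vertices, by (2) and (4). At all other nodes $\gamma$ is unchanged. This completes Case 2.

For the time bound, recall that $T$ has at most $n+1$ nodes, so the bags have total size $O(\kappa n)$. After one traversal of $T$, the side on which a cell or a vertex of $Y$ lies can be read from the adhesion and one representative node. A violation of (N) is therefore found and repaired in time $\kappa^{O(1)}m$, and this happens at most $\kappa n$ times. Once repeated terms are dropped from the sweep, the final construction handles $O(m)$ separations of size $O(m)$. ∎

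## 5 THE EXACT ALGORITHM

Procedure *min-load*, shown in Figure 2, computes the cost of the central cell recursively and then substitutes a gadget for the cell. The value of $\kappa$ is the same in all calls.

---

PROCEDURE min-load($G,W$)

$G=(V,E)$, $W\subseteq V$, $|W|\le2\kappa$.

1. Run the search of Section 3.2. If it finds no ladder, apply Lemma 3.4 and return a decomposition of minimum load or "*failure*".
2. Center the ladder by Lemma 4.2. Let $\lambda$ be its width.
3. Call min-load($\widehat Q_0,\,X^-\cup X^+$). If it fails, set $h^*=\kappa+1$. Otherwise let $h^*$ be the load returned, and extract a sweep of $Q_0$ of cost $h^*$.
4. Obtain $G^*$ by replacing $Q_0$ by $J_{h^*-\lambda}$. Call min-load($G^*,W$). If it fails, return "*failure*".
5. Convert the decomposition of $G^*$ into one of $G$ by Lemma 4.5, and return it.

---

Figure 2: Find a decomposition of minimum load.

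**Lemma 5.1** *Procedure min-load($G,W$) returns a decomposition of load $\mathrm{ld}(G,W)$ if this number is at most $\kappa$, and returns failure otherwise. It takes time $2^{O(\kappa\lg\kappa)}m^3$.*

PROOF Let $\nu=|V\setminus W|$. If the interior of $Q_0$ has $\rho$ vertices, the two recursive calls have $\rho$ and $\nu-\rho$ non-terminals. Both numbers are positive, and $|X^-\cup X^+|\le2\kappa$. So we may use induction on $\nu$, and there are at most $\max(1,2\nu-1)$ calls in all.

Step 1 is correct by Lemmas 3.2 and 3.4. By induction and Lemma 4.3, step 3 computes $h^*=\min(h(Q_0),\kappa+1)$, and $\lambda+1\le h^*\le2\lambda$. So the gadget exists, and its cost is $h^*$ by Lemma 4.4.

Since $h^*\le h(Q_0)$, Lemma 4.5 turns any decomposition of $G$ of load $\ell\le\kappa$ into one of $G^*$ of load at most $\ell$.

For the reverse direction, the gadget satisfies (L3) and keeps all edges inside $X^-$ and inside $X^+$. Hence $G^*$ has a centered ladder with the same $Y$ and $Y'$, whose central cell is the gadget. The graph $G$ arises from $G^*$ by replacing this cell by $Q_0$. Either $h^*>\kappa$, or step 3 supplied a sweep of $Q_0$ of cost $h^*$. So Lemma 4.5 applies in this direction too.

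Thus $\mathrm{ld}(G,W)$ and $\mathrm{ld}(G^*,W)$ are equal or both exceed $\kappa$, and steps 4 and 5 are correct.

A recursive call adds no vertices and $O(\kappa^2)$ edges, so every graph encountered has size $O(\kappa^2m)$. By Lemmas 3.3, 3.4, 4.2 and 4.5, each of the $O(n)$ calls spends time $2^{O(\kappa\lg\kappa)}m^2$ outside its subcalls. ∎

**Theorem 5.2** *There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $k$, finds a triangulation of $G$ of clique number at most $k+1$, or correctly reports that the treewidth of $G$ exceeds $k$. It runs in time $2^{O(k\lg k)}n^4$.*

PROOF Given an instance of SUBSET TREEWIDTH, run min-load($G,W$) with $\kappa=k+1$. Here $|W|=k+2\le2\kappa$. A decomposition of width at most $k$ has load at most $\kappa$, so failure implies that the treewidth exceeds $k$.

Otherwise let $X=\bigcup_t\gamma(t)$, which contains $W$. Every vertex outside $X$ occurs in exactly one bag. Hence each component of $G-X$ occurs in exactly one bag, and that bag contains all its neighbors. The sets $\beta(t)\cap X=\gamma(t)$ therefore form a tree decomposition of the torso of $X$, of width at most $k$.

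So SUBSET TREEWIDTH is solvable in time $2^{O(k\lg k)}m^3$. Apply Theorem 2.3 with $c=3$, and make each bag of the resulting decomposition a clique. ∎

## 6 CONCLUSIONS

We reduced the exponent in the running time of optimal triangulation from $O(k^2)$ to $O(k\lg k)$, while keeping the factor $n^4$. The result is asymptotic. The constant in the exponent is large, and we have not implemented the algorithm. It also stores $2^{O(k\lg k)}$ separators, whereas the algorithms of Korhonen and Lokshtanov use polynomial space.

Two questions remain. The first is whether time $2^{O(k)}n^{O(1)}$ suffices for the optimum, or even for a factor below 2. The second is whether our dependence on $k$ can be combined with linear dependence on $n$.
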